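\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfl}{\mathsf{l}}
\newcommand{\rmB}{\mathrm{B}}
\newcommand{\rmd}{\mathrm{d}}
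\newcommand{\rme}{\mathrm{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Asl}{\operatorname{Asl}}

\title{Scaling Limits and the Full Range of Aging\\ in a Spin Glass System with Logarithmic Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random walk on the two-dimensional discrete torus waits at each vertex $x$ for an exponential time with mean $\rme^{\beta h_x}$, where $h$ is the discrete Gaussian free field. Cortines, Gold and Louidor found its scaling limit at low temperature on the equilibrium timescale. We treat the shorter timescales. On the diffusive scale we obtain a limit for every $\beta>0$. It is Liouville Brownian motion above the critical temperature and critical Liouville Brownian motion at it. Below it, the limit is the critical process time-changed by the inverse of an independent stable subordinator. At low temperature we also find the limit on all scales between the diffusive one and equilibrium, and we determine exactly the times at which the walk ages according to the arcsine law. For a walk started in a corner of the box, these are all the times which diverge and are negligible compared to the equilibrium time.
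\end{abstract}

\section{Introduction}

\subsection{Setup and main results}

The model has two layers of randomness. The first is the discrete Gaussian free field (DGFF) $h_N$ on $V_N:=\{0,\dots,N-1\}^2$, whose covariance is the Green function of simple random walk killed when it leaves $V_N$. The second is a Markov chain $X_N$ on the torus $V_N^*$ obtained by gluing opposite sides of $V_N$. Given $h_N$ and $\beta>0$, this chain stays at $x$ for an exponential time with mean $\rme^{\beta h_{N,x}}$ and then moves to a uniformly chosen neighbor. It starts from an arbitrary deterministic vertex $x_N$.

We write $|x-y|$ for the Euclidean distance on the torus, $\rmB_r(x)$ for the corresponding open ball, and $d(x)$ for one plus the distance from $x$ to $\bbZ^2\setminus V_N$. Measures on $V_N^*$ are viewed as measures on $\bbT:=\bbR^2/\bbZ^2$ through $x\mapsto x/N$. Set
\[
g:=\frac2\pi,\qquad \alpha:=\frac{2}{\sqrt g},\qquad a:=\min\Big\{1,\frac\alpha\beta\Big\},\qquad m_N:=\alpha g\log N-\frac{3}{2\alpha}\log\log N .
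\]
The main theorem of Cortines, Gold and Louidor~\cite{CGL} concerns $\beta>\alpha$ and the equilibrium timescale
\[
s_N:=g\,\rme^{\beta m_N}\log N .
\]
It states that $N^{-1}X_N(s_N\,\cdot)$ converges to a spatial K-process, which hops between the atoms of the limiting Gibbs measure. Our aim is to describe the walk before that time, and at the remaining temperatures.

The limits are built from the following static results. Define
\begin{equation}\label{e:mu}
\mu_N:=\frac1{\cZ_N}\sum_{x\in V_N}\rme^{\beta h_{N,x}}\delta_x,\qquad
\cZ_N:=\begin{cases}N^{2+g\beta^2/2}&\text{if }\beta<\alpha,\\ \rme^{\alpha m_N}\log N&\text{if }\beta=\alpha,\\ \rme^{\beta m_N}&\text{if }\beta>\alpha.\end{cases}
\end{equation}
\begin{itemize}
\item[(F1)] If $\beta\le\alpha$, then $\mu_N$ converges in law to a constant multiple $\mu$ of the Liouville measure, with parameter $\beta$, of the continuum free field on the unit square. See \cite[Theorem~5.12]{RV14} for $\beta<\alpha$ and \cite[Theorem~2.3]{BGL} for $\beta=\alpha$.
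\item[(F2)] The points $(x/N,\,h_{N,x}-m_N)$ converge in law to a Poisson process with random intensity $Z(\rmd x)\otimes\rme^{-\alpha u}\rmd u$, decorated by i.i.d.\ clusters. If $\beta>\alpha$, then $\mu_N$ converges in law to $\sum t\delta_x$, where $(x,t)$ runs over a Poisson process with intensity $Z(\rmd x)\otimes\kappa_\beta t^{-1-a}\rmd t$ and $\kappa_\beta\in(0,\infty)$ is a constant \cite[Theorems~2.1 and~2.6]{BL18}. The measure $Z$ is a constant multiple of the critical Liouville measure \cite[Theorem~2.9]{BL20}.
\end{itemize}
For $\beta>\alpha$ we put
\[
\mu:=\frac{\pi\kappa_\beta}{\sin(\pi a)}\,Z .
\]
For every $\beta$, the measure $\mu$ is almost surely finite, non-zero and without atoms.

Suppose that $x_N/N\to x_\infty\in\bbT$. Let $\sfB$ be a Brownian motion on $\bbT$ with generator $\frac14\Delta$, started at $x_\infty$, and let $A$ be its positive continuous additive functional with Revuz measure $\mu$. We check below that $A$ is well defined and strictly increasing. Let $S$ be an independent subordinator with $\bbE\rme^{-\lambda S(t)}=\rme^{-t\lambda^a}$, so that $S(t)=t$ when $\beta\le\alpha$. The \emph{diffusive timescale} is
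\[
t_N^*:=(g\log N)^{1-1/a}\cZ_N .
\]
It equals $\cZ_N$ when $\beta\le\alpha$, and $s_N(g\log N)^{-\beta/\alpha}$ when $\beta>\alpha$.

\begin{mainthm}\label{thm:A}
Let $\beta>0$ and suppose that $x_N/N\to x_\infty$. Then
\[
\Big(\tfrac1N X_N(t_N^*t):t\ge0\Big)\Longrightarrow\Big(\sfB\circ A^{-1}\circ S^{-1}(t):t\ge0\Big)
\]
in the Skorokhod topology, and the limit is continuous. The convergence is quenched: the conditional law of the left side given $h_N$ converges in distribution to the conditional law of the right side given $\mu$.
\end{mainthm}

For $\beta>\alpha$, attach to each jump time $u$ of $S$ an independent sample from $Z/Z(\bbT)$. The \emph{hopping process} $\mathsf Y$ equals this sample on the interval $[S(u-),S(u))$. This defines $\mathsf Y(t)$ for almost every $t$.

\begin{mainthm}\label{thm:B}
Let $\beta>\alpha$, and suppose that $t_N/t_N^*\to\infty$ and $t_N/s_N\to0$. Then for every $\mathfrak t>0$,
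\[
\Big(\tfrac1N X_N(t_Nt):t\in[0,\mathfrak t]\Big)\Longrightarrow\Big(\mathsf Y(t):t\in[0,\mathfrak t]\Big)
\]
with respect to the metric $\int_0^{\mathfrak t}|f_1(t)-f_2(t)|\,\rmd t$, in the same quenched sense.
\end{mainthm}

The last result identifies all the times at which the walk ages. Let
\[
\Asl_a(v):=\frac{\sin(\pi a)}{\pi}\int_0^v u^{a-1}(1-u)^{-a}\,\rmd u
\]
be the distribution function of the generalized arcsine law.

\begin{mainthm}\label{thm:C}
Let $\beta>\alpha$ and $\theta>0$. Let $t_N,r_N\to\infty$ with $\log r_N=o(\log t_N)$. Then
\begin{equation}\label{e:aging}
\bbP\Big(\big|X_N((1+\theta)t_N)-X_N(t_N)\big|\le r_N\,\Big|\,h_N\Big)\longrightarrow\Asl_a\Big(\frac1{1+\theta}\Big)
\end{equation}
in probability if and only if
\begin{equation}\label{e:range}
\frac{\log t_N}{\sqrt{\log d(x_N)}}\longrightarrow\infty\qquad\text{and}\qquad\frac{t_N}{s_N}\longrightarrow0 .
\end{equation}
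\end{mainthm}

\subsection{Interpreting the limiting processes}

The process $\sfB\circ A^{-1}$ is Liouville Brownian motion \cite{GRV,Ber}, in its critical form \cite{RV15} when $\beta\ge\alpha$. Theorem~\ref{thm:A} therefore exhibits freezing at the level of trajectories. Once $\beta$ exceeds $\alpha$, the measure driving the motion stops changing, up to a constant. Lowering the temperature further only lengthens the pauses inserted by $S^{-1}$.

On the scales of Theorem~\ref{thm:B}, the walk mixes between two pauses. Continuity is lost, and the field is seen only through the law of the resting places. On the scale $s_N$ the walk starts returning to the same traps, which gives the K-process of~\cite{CGL}.

The first condition in~\eqref{e:range} says that $t_N$ is much larger than the typical size of the first holding time. For a walk started in the bulk it reads $\log t_N\gg\sqrt{\log N}$. For a walk started in a corner, as in~\cite{CGL}, it is automatic, and aging holds whenever $1\ll t_N\ll s_N$. Since $r_N$ may diverge arbitrarily slowly, the traps have bounded size. Below the diffusive scale we prove aging, but we do not identify a spatial scaling limit.

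\subsection{Motivation and related work}

\subsubsection{Aging}
Aging in logarithmically correlated potentials was predicted in~\cite{CLD}. The closest work to ours is that of Cortines, Louidor, Ma and Svejda~\cite{CLMS}. They prove the arcsine law for this model at times of order $s_N(\log N)^{-\gamma\beta/\alpha}$, with $\gamma$ in a compact subset of $(0,1)$. These times lie strictly between $t_N^*$, which corresponds to $\gamma=1$, and $s_N$. Theorem~\ref{thm:C} replaces this polylogarithmic window by the optimal range.

The picture of isolated traps of bounded size, lying of order $\log\log N$ below the maximum, is also established in~\cite{CLMS}. There the normalized number of such traps is shown to be tight, and it is remarked that it should have a limit. Section~\ref{s:low} proves a law of large numbers of this kind, with traps measured by their total depth. We do not use the results of~\cite{CLMS}.

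\subsubsection{Trap models and Liouville Brownian motion}
For i.i.d.\ heavy-tailed depths, aging in two dimensions is due to Ben Arous, \v Cern\'y and Mountford~\cite{BCM}. The diffusive limit is then the fractional kinetics process $\sfB\circ S^{-1}$ \cite{BC07}. Our derivation of aging from a stable clock follows the scheme of~\cite{BC08}.

At high temperature, Ooi~\cite{Ooi} proved convergence to Liouville Brownian motion for the massive field in the $L^2$ regime, which corresponds to $\beta<\alpha/\sqrt2$. See also~\cite{CY} on discrete approximations of time-changed Brownian motions. We know of no earlier diffusive limit for the walk $X_N$ when $\beta\ge\alpha$.

\subsection{Heuristics and outline}

Let $\beta>\alpha$. In $N^2\log N/\ell$ steps the walk finds a fraction of order $1/\ell$ of the traps. It is thus held by the top $\ell$ or so, which lie near height $m_N-\alpha^{-1}\log\ell$. These heights are beyond the reach of (F2).

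To reach them, we split off from $h_N$ a small independent field, of variance $T=(\log\log N)^6$. It is almost constant on each trap and independent between traps. On the relevant traps it takes values near $\alpha T$, where its density is almost exactly exponential with rate $\alpha$. Given the rest of the field, lowering the threshold by $u$ therefore multiplies the expected number of traps by $\rme^{\alpha u}$. The case $u=0$ is known from (F2), and this determines the rest. Splitting off a small independent field to expose an exponential law goes back to Biskup and Louidor~\cite{BL16}.

For the dynamics, we regard the Laplace transform of the clock as the survival probability among many small obstacles. Each obstacle may be replaced by its capacity, as in the homogenization of perforated domains~\cite{CM}. This requires the logarithmic potential of the obstacles to be controlled at typical points. A continuum estimate of this type underlies~\cite{RV15}.

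Section~\ref{s:dyn} proves the limit theorems for deterministic landscapes satisfying four conditions. Section~\ref{s:reg} gives estimates for $\mu_N$ and verifies the conditions for $\beta\le\alpha$. Section~\ref{s:low} verifies them for $\beta>\alpha$. Section~\ref{s:final} concludes, and reduces aging at short times to aging on the diffusive scale of a smaller, random box. Appendix~\ref{s:app} proves two facts about Green functions.

Throughout, $n:=\log N$, $L:=\log n$ and $\rho:=N\rme^{-\sqrt n}$. Constants $c,C$ are independent of $N$. ``With high probability'' means with probability tending to one as $N\to\infty$. In an iterated limit, the limit in $N$ is a $\limsup$.

\section{From the Trapping Landscape to the Walk}\label{s:dyn}

In this section the environment is deterministic, and $\sfP_x$, $\sfE_x$ refer to the walk. The subscript is omitted when the walk starts at $x_N$. We assume that $x_N/N\to x_\infty$.

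\subsection{Regular landscapes}

A \emph{landscape} consists of the following data for each $N$:
\begin{itemize}
\item depths $w(x)>0$ for $x\in V_N^*$, with $w(U):=\sum_{x\in U}w(x)$;
\item a partition of $V_N^*$ into \emph{cells} $Q$ of diameter $N^{o(1)}$, a marked vertex $x_Q$ in each, and a family $\cT$ of cells, called \emph{traps};
\item a number $\ell$, such that either $\ell=gn$ (the \emph{diffusive regime}), or $\ell\to\infty$ and $\ell=o(n)$ (the \emph{mixing regime}).
\end{itemize}
Put $\omega:=gn/\ell$ and let $Y$ be the simple random walk on $V_N^*$ with jump rate $\omega N^2$. Define
\[
\sfC_N(t):=\frac{N^2}{\ell}\int_0^tw(Y_s)\,\rmd s,\qquad\sigma_N:=\sfC_N^{-1},\qquad X:=Y\circ\sigma_N .
\]
Then $X$ has mean holding time $w(x)/(gn)$ at $x$. It is reversible with respect to $w$, so
\begin{equation}\label{e:rev}
\sfP_x(X(t)\in U)\le w(U)/w(x)\qquad\text{for all }t,\ x\text{ and }U .
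\end{equation}

Let $\sfl(x,y):=1+\log(N/(|x-y|\vee1))$. Since cells have diameter $N^{o(1)}$, we have $\sfl(x,y)\le C\,\sfl(x,x_Q)$ for all $x$ and all $y\in Q$. By Lemma~\ref{l:K}, the resolvent kernel of $Y$ satisfies
\begin{equation}\label{e:K}
\sfK_q^N(x,y):=N^2\!\int_0^\infty\!\rme^{-qt}\,\sfP_x(Y_t=y)\,\rmd t=\frac1q+\frac1\omega\Big(g\log\frac{N}{|x-y|\vee1}+O_q(1)\Big).
\end{equation}
In particular $\sfK^N_q\le C_q\,\sfl$, and $\sfK_q^N(x,y)=(1+o(1))\ell$ when $x,y$ lie in the same cell. After rescaling space by $N$, the kernel converges uniformly away from the diagonal to a kernel $\sfK_q$. This is the resolvent density of $\sfB$ in the diffusive regime, and the constant $1/q$ in the mixing regime.

For $\lambda>0$ define the \emph{capacity measure}
\[
\nu_N^\lambda:=\frac1\ell\sum_Q\frac{\lambda w(Q)}{1+\lambda w(Q)}\,\delta_{x_Q},\qquad\nu_N:=\nu_N^1 ,
\]
and for a trap $Q$ let
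\[
P_\delta(Q):=\sum_{Q'\in\cT\setminus\{Q\}\,:\,|x_Q-x_{Q'}|\le\delta N}\sfl(x_Q,x_{Q'})\,\nu_N(Q') .
\]
Let $a\in(0,1]$, with $a<1$ in the mixing regime, and let $\mu$ be a finite non-zero measure on $\bbT$ without atoms. We call the landscape \emph{$(a,\mu)$-regular} if the following hold.
\begin{itemize}
\item[(R1)] $\nu_N^\lambda\to\lambda^a\mu$ weakly for every $\lambda>0$, and $\sum_{Q\notin\cT}\nu_N(Q)\to0$.
\item[(R2)] $\sum_{Q\in\cT}\nu_N(Q)(P_\delta(Q)\wedge1)\to0$ as $N\to\infty$ and then $\delta\to0$.
\item[(R3)] $\sum_{Q\,:\,|x_Q-x_N|\le\delta N}\sfl(x_N,x_Q)\nu_N(Q)\to0$ as $N\to\infty$ and then $\delta\to0$.
\item[(R4)] If $a<1$, the marked vertices of distinct traps are at least $3\rho$ apart, and
\[
\frac1\ell\sum_{Q\in\cT}\Big(w\big(\rmB_\rho(x_Q)\setminus\rmB_r(x_Q)\big)\wedge1\Big)\to0\quad\text{as }N\to\infty\text{ and then }r\to\infty .
\]
\end{itemize}

Regularity is stable in the following sense. If $\lambda_N\to\lambda$ uniformly on $\bbT$, with $\lambda$ continuous and positive, then
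\begin{equation}\label{e:stable}
\text{the depths }\lambda_N(x/N)\,w(x)\text{ form an }(a,\lambda^a\mu)\text{-regular landscape.}
\end{equation}
Indeed, (R1) follows from monotonicity in $\lambda$ and a partition of unity, and the other sums change by bounded factors.

In the mixing regime we put $A_t:=\mu(\bbT)t$. In the diffusive regime, (R2), (R3) and lower semicontinuity show that $\sfK_1\mu$ is finite at $x_\infty$ and $\mu$-almost everywhere. Thus $\mu$ is an increasing limit of measures of finite energy and charges no polar set, so its additive functional $A$ exists \cite[Section~5.1]{FOT}. Because $\sfB$ has a transition density, $A$ can be started at any $x$ with $\sfK_1\mu(x)<\infty$, and at such points
\begin{equation}\label{e:revuz}
\sfE_x\int_0^\infty\rme^{-qt}f(\sfB_t)\,\rmd A_t=\sfK_q(f\mu)(x)
\end{equation}
for bounded measurable $f$. The ergodic theorem gives $A_t\to\infty$.

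\begin{prop}\label{p:dyn}
Suppose that the landscape is $(a,\mu)$-regular and that $A$ is strictly increasing.
\begin{itemize}
\item[(i)] In the diffusive regime, $X/N\Rightarrow\sfB\circ A^{-1}\circ S^{-1}$ in the Skorokhod topology.
\item[(ii)] In the mixing regime, $X/N$ converges in law, in the metric of Theorem~\ref{thm:B}, to the hopping process with locations sampled from $\mu/\mu(\bbT)$.
\item[(iii)] If $a<1$, $r_N\to\infty$ and $r_N\le\sqrt N$, then $\sfP(|X(1+\theta)-X(1)|\le r_N)\to\Asl_a(1/(1+\theta))$ in both regimes.
\end{itemize}
\end{prop}

\subsection{The clock process}

Let $\sfH_Q$ be the hitting time of $Q$ by $Y$. For a set $\cA$ of vertices, let $\sfC_N^{\cA}$ be the clock with $w$ replaced by $w\mathbf 1_\cA$.

\begin{lem}\label{l:hit}
Fix $q,t,\eps>0$. For $N$ large, all $x$, $Q$, $\cA$, and all $[0,1]$-valued functions $f$ of the cells,
\begin{align}
\sfP_x(\sfH_Q\le1/q)&\le3\,\sfK_q^N(x,x_Q)/\ell,\label{e:hit}\\
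\sfE\big[\sfC_N^\cA(t)\wedge1\big]&\le\frac{C_t}{\ell}\sum_Q\sfl(x_N,x_Q)\big(w(Q\cap\cA)\wedge1\big),\label{e:time}\\
\sum_Q\sfl(x_N,x_Q)\nu_N(Q)f(Q)&\le\eps+C_\eps\sum_Q\nu_N(Q)f(Q).\label{e:UI}
\end{align}
\end{lem}

\begin{proof}
The strong Markov property gives $\sfK_q^N(x,x_Q)\ge\sfE_x[\rme^{-q\sfH_Q}]\min_{z\in Q}\sfK^N_q(z,x_Q)$, and~\eqref{e:hit} follows from~\eqref{e:K}. The contribution of $Q$ to $\sfC_N^\cA(t)$ has mean at most $C_t\,\sfl(x_N,x_Q)w(Q\cap\cA)/\ell$, and it vanishes unless $\sfH_Q\le t$. This gives~\eqref{e:time}. For~\eqref{e:UI}, split the sum at distance $\delta N$ from $x_N$ and use (R3).
\end{proof}

By~\eqref{e:time}, \eqref{e:UI} and (R1), the cells outside $\cT$ contribute $o(1)$ to $\sfC_N(t)$ in probability. We may therefore set $w=0$ on these cells when computing the limit of the clock, and we do so in the next lemma. Functions on $V_N^*$ are viewed as step functions on $\bbT$.

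\begin{lem}\label{l:res}
Let $q>0$ and let $f_N:V_N^*\to[0,1]$ converge to $f$ in $L^1(\bbT)$. Put
\[
u_N(x):=\sfE_x\int_0^\infty\rme^{-qt-\sfC_N(t)}f_N(Y_t)\,\rmd t .
\]
Then $u_N\to u$ in $L^1(\bbT)$ and $u_N(x_N)\to u(x_\infty)$. Here $u(x):=\sfE_x\int_0^\infty\rme^{-qt-A_t}f(\sfB_t)\,\rmd t$ in the diffusive regime, and $u:=(q+\mu(\bbT))^{-1}\int f$ in the mixing regime.
\end{lem}

\begin{proof}
Let $F_N:=N^{-2}\sum_y\sfK_q^N(\cdot,y)f_N(y)$. The kernels are bounded in $L^2$, so $F_N$ converges uniformly to the continuous function $F:=\int\sfK_q(\cdot,y)f(y)\,\rmd y$. With $b_N(y):=w(y)u_N(y)/\ell$, the Feynman--Kac formula reads
\begin{equation}\label{e:FK}
u_N=F_N-\sum_y\sfK_q^N(\cdot,y)\,b_N(y),\qquad0\le u_N\le F_N\le1/q .
\end{equation}

Fix a trap $Q$. Evaluating~\eqref{e:FK} in $Q$ gives $\ell\,b_N(Q)\le(1+o(1))/q$. Hence for $x\in Q$ the terms with $y\in Q$ add up to $\ell\,b_N(Q)+o(1)$. Let $\bar u_Q$ be the $w$-weighted average over $Q$ of $F_N-\sum_{y\notin Q}\sfK_q^N(\cdot,y)b_N(y)$. Multiplying~\eqref{e:FK} by $w(x)/\ell$ and summing over $x\in Q$, we get
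\[
b_N(Q)=\frac{w(Q)}{\ell}\big(\bar u_Q-\ell\,b_N(Q)+o(1)\big),\quad\text{that is,}\quad b_N(Q)=\nu_N(Q)\big(\bar u_Q+o(1)\big),
\]
uniformly in $Q$. In particular $-o(1)\le\bar u_Q\le1/q$ and $b_N(Q)\le C\nu_N(Q)$.

Pass to a subsequence along which $b_N\to b\le C\mu$ weakly, and put $v:=F-\sfK_qb$. Then $u_N\to v$ in $L^1$, because the kernels are uniformly integrable, and $u_N(x_N)\to v(x_\infty)$ by (R3). Let $\sfK_q^\delta$ be continuous kernels which vanish near the diagonal, equal $\sfK_q$ at distance at least $\delta$, and increase as $\delta\downarrow0$. The bounds on $\bar u_Q$ and $b_N(Q)$ give
\[
\big|\bar u_Q-(F-\sfK_q^\delta b)^+(x_Q/N)\big|\le C\big(P_{2\delta}(Q)\wedge1\big)+o(1).
\]
Letting $N\to\infty$ and $\delta\to0$, we obtain $b=v^+\mu$ from (R1) and (R2).

In the mixing regime $v$ is a non-negative constant with $qv=\int f-v\mu(\bbT)$, so $v=u$. In the diffusive regime $\sfK_qb\le F$ holds Lebesgue-almost everywhere. It then holds everywhere, since $\sfK_qb$ is $q$-excessive and $F$ is continuous. Thus $v\ge0$ and $v=F-\sfK_q(v\mu)$. By~\eqref{e:revuz}, $u$ solves the same equation wherever $\sfK_1\mu<\infty$. Both $u\mu$ and $v\mu$ have finite energy, their potentials being at most $1/q$ $\mu$-almost everywhere. As $\sfK_q$ is positive definite,
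\[
\int(u-v)^2\,\rmd\mu=-\iint\sfK_q(x,y)\,(u-v)(x)\,(u-v)(y)\,\mu(\rmd x)\mu(\rmd y)\le0 .
\]
Hence $u\mu=v\mu$. The equation now gives $u=v$ almost everywhere and at $x_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:dyn}(i) and (ii)]
Let $0=\tau_0<\tau_1<\dots<\tau_m$ have independent exponential gaps with arbitrary rates, independent of $Y$. Let $f_i:\bbT\to[0,1]$ and $\lambda_i:\bbT\to(0,\infty)$ be continuous. By the Markov property, \eqref{e:stable} and $m$ applications of Lemma~\ref{l:res}, the quantity
\begin{equation}\label{e:fdd}
\sfE\prod_{i=1}^mf_i(Y_{\tau_i}/N)\exp\Big(-\int_{\tau_{i-1}}^{\tau_i}\lambda_i(Y_t/N)\,\rmd\sfC_N(t)\Big)
\end{equation}
converges.

In the diffusive regime take the $\lambda_i$ constant. The limit is then the same expression for the pair $(\sfB,S\circ A)$. Letting $\lambda_i\downarrow0$ shows that $\sfC_N(t)$ is tight for each $t$. So $(Y/N,\rmd\sfC_N)$ is tight, with the vague topology in the second coordinate. By uniqueness of Laplace transforms in the rates, any limit point has the finite-dimensional distributions of $(\sfB,S\circ A)$ at almost all times. By right-continuity it has them at all times. Since $S\circ A$ is strictly increasing and unbounded, we have, jointly with $Y/N\Rightarrow\sfB$,
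\begin{equation}\label{e:sigma}
\sigma_N\Longrightarrow\sigma:=A^{-1}\circ S^{-1}\qquad\text{locally uniformly.}
\end{equation}
This proves (i).

In the mixing regime take $f_i=1$. The limit of~\eqref{e:fdd} is $\sfE\exp(-\sum_i(\tau_i-\tau_{i-1})\int\lambda_i^a\,\rmd\mu)$. As before, it follows that the measure $\Pi_N:=\rmd\sfC_N(t)\,\delta_{Y_t/N}(\rmd x)$ converges vaguely in law to the measure $\Pi$ which puts each jump of $\sfC:=S\circ A$ at an independent location with law $\mu/\mu(\bbT)$. In particular~\eqref{e:sigma} holds again.

Couple the measures so that $\Pi_N\to\Pi$ almost surely. Let $(t,z)$ be an atom of $\Pi$, and let $t\pm\delta$ be continuity points of $\sfC$. The interval $[\sfC_N(t-\delta),\sfC_N(t+\delta)]$ converges to an interval containing $[\sfC(t-),\sfC(t)]$. The time which $X/N$ spends in it at distance at least $\delta$ from $z$ is asymptotically at most $\sfC(t+\delta)-\sfC(t)+\sfC(t-)-\sfC(t-\delta)$. This vanishes as $\delta\to0$. Finitely many jump intervals cover all but an arbitrarily small part of $[0,\mathfrak t]$, and (ii) follows.
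\end{proof}

\subsection{Localization and aging}

Now let $a<1$, and restore the original depths outside the traps. For $\eta\in(0,1)$, call a vertex \emph{deep} if it lies in a trap and $w(x)\ge\eta$. Let $\cT_\eta$ be the set of traps containing a deep vertex.

\begin{lem}\label{l:shallow}
Let $\cA$ be the set of vertices which are not deep. For each $t$, we have $\sfE[\sfC_N^\cA(t)\wedge1]\to0$ as $N\to\infty$ and then $\eta\to0$.
\end{lem}

\begin{proof}
Fix $r$ and put $\eta':=|\rmB_r|\,\eta$. For a trap $Q$,
\[
w(Q\cap\cA)\le w(Q\setminus\rmB_r(x_Q))+\big(w(Q)\wedge\eta'\big).
\]
By (R1), $\ell^{-1}\sum_Q(w(Q)\wedge\eta')\le2\eta'\nu_N^{1/\eta'}(\bbT)\to2(\eta')^{1-a}\mu(\bbT)$. Taking $r$ large and then $\eta$ small, (R1) and (R4) make $\ell^{-1}\sum_Q(w(Q\cap\cA)\wedge1)$ as small as we like. Now apply~\eqref{e:time} and~\eqref{e:UI}.
\end{proof}

\begin{lem}\label{l:visits}
Fix $t,\eta,\eps>0$. For all small $\delta'>0$ and then all large $N$, the following hold with probability at least $1-\eps$.
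\begin{itemize}
\item[(a)] Suppose that $s<s'\le t$, $Y_s\in Q$ and $Y_{s'}\in Q'$, with $Q,Q'\in\cT_\eta$. Then $Q=Q'$ if and only if $s'-s\le\delta'$. In that case $Y$ stays in $\rmB_\rho(x_Q)$ during $[s,s']$.
\item[(b)] Every $Q\in\cT_\eta$ with $\sfH_Q\le t$ satisfies $w(\rmB_\rho(x_Q)\setminus\rmB_{r_N/2}(x_Q))\le\eps\eta$.
\end{itemize}
\end{lem}

\begin{proof}
For $Q\in\cT_\eta$ we have $1/\ell\le2\nu_N(Q)/\eta$. Hence~\eqref{e:hit} gives
\begin{equation}\label{e:visit}
\sfP(\sfH_Q\le t)\le C_{t,\eta}\,\sfl(x_N,x_Q)\,\nu_N(Q),
\end{equation}
and the sum over $Q$ is bounded by~\eqref{e:UI}. By (R4), only $o(\ell)$ traps violate the inequality in (b). Their $\nu_N$-mass is $o(1)$, so (b) holds with high probability by~\eqref{e:UI}.

For (a), restart $Y$ at $\sfH_Q$ and consider three events.
\begin{itemize}
\item It takes longer than $\delta'$ to leave $\rmB_\rho(x_Q)$. This has probability $o(1)$, since $\rho=o(N)$.
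\item After leaving that ball, it returns to $Q$ within time $t$. By~\eqref{e:K} and~\eqref{e:hit}, this has probability at most $C_t(1/\ell+n^{-1/2})=o(1)$.
\item It hits another trap of $\cT_\eta$ within time $2\delta'$. Put $q:=1/(2\delta')\ge1$ and use $\sfK_q^N\le\sfK_1^N$ for nearby traps. By~\eqref{e:hit}, for any $\delta$ this has probability at most
\[
C_\eta\Big(P_\delta(Q)\wedge1+\sup_{|x-y|\ge\delta}\sfK_q(x,y)+o(1)\Big).
\]
\end{itemize}
Multiply by~\eqref{e:visit} and sum over $Q$. By (R2) and~\eqref{e:UI}, the terms with $P_\delta$ have a small sum if $\delta$ is small. For fixed $\delta$, the supremum vanishes as $q\to\infty$.

So with probability at least $1-\eps/2$, none of the three events occurs for any trap of $\cT_\eta$ hit by time $t$. Then, up to time $t$, each such trap is visited only during $[\sfH_Q,\sfH_Q+\delta']$ and before the walk leaves $\rmB_\rho(x_Q)$. The hitting times of distinct such traps differ by more than $2\delta'$. This implies (a).
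\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:dyn}(iii)]
Fix $\eps>0$ and let $s_1:=1$, $s_2:=1+\theta$. Almost surely $S$ jumps over a given level \cite[Chapter~III]{Bertoin}. So we can fix $\zeta\in(0,\min\{1,\theta\}/2)$ such that, with probability at least $1-\eps$, $\sigma$ is constant on both intervals $[s_i-\zeta,s_i+\zeta]$.

By~\eqref{e:sigma} and Lemma~\ref{l:shallow}, we can choose $t$ and then $\eta$ so that the following hold for large $N$. First, $\sfP(\sigma_N(2+\theta)>t)\le\eps$. Second, the expected time in $[0,2+\theta]$ at which $X$ is not at a deep vertex is at most $\eps\zeta$. There are then deterministic times $s_i^-\in(s_i-\zeta,s_i)$ and $s_i^+\in(s_i,s_i+\zeta)$, depending on $N$, such that each $X(s_i^\pm)$ is deep with probability at least $1-\eps$. Let $Q_i$ be the cell containing $X(s_i^-)$.

Choose $\delta'$ as in Lemma~\ref{l:visits}, so small that also $\sfP(0<\sigma(s_2)-\sigma(s_1)\le2\delta')\le\eps$. Outside an event of probability $C\eps$, we have $\sigma_N(s_i+\zeta)-\sigma_N(s_i-\zeta)<\delta'/2$, and Lemma~\ref{l:visits}(a) gives $X(s_i)\in\rmB_\rho(x_{Q_i})$. Apply the Markov property at time $s_i^-$, together with~\eqref{e:rev} and Lemma~\ref{l:visits}(b). At the cost of another $C\eps$, we get $X(s_i)\in\rmB_{r_N/2}(x_{Q_i})$ for $i=1,2$.

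Distinct traps are $3\rho$ apart. Therefore, outside an event of probability $C\eps$,
\[
|X(s_2)-X(s_1)|\le r_N\iff Q_1=Q_2\iff\sigma_N(s_2^-)-\sigma_N(s_1^-)\le\delta' .
\]
By~\eqref{e:sigma}, the probability of the last event is eventually within $C\eps$ of $\sfP(\sigma(s_1)=\sigma(s_2))$. This is the probability that $S$ jumps over $[1,1+\theta]$, which equals $\Asl_a(1/(1+\theta))$ by the arcsine law for stable subordinators \cite[Chapter~III]{Bertoin}.
\end{proof}

\section{The Trapping Landscape: Regularity of the Gibbs Measure}\label{s:reg}

We return to the DGFF and write $h=h_N$. Given $\ell$ as in Section~\ref{s:dyn}, with $\ell=gn$ if $\beta\le\alpha$, put
\begin{equation}\label{e:w}
w:=\ell^{1/a}\mu_N,\qquad t_N:=gn\,\cZ_N\,\ell^{-1/a}.
\end{equation}
The walk $X$ of Section~\ref{s:dyn} is then $X_N(t_N\,\cdot)$. This section and the next prove the following.

\begin{prop}\label{p:static}
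Let $\beta>0$. Cells, marked vertices and traps can be chosen so that the following holds. Every subsequence has a further subsequence along which the fields can be coupled with $\mu$ in such a way that the landscape~\eqref{e:w} is almost surely $(a,\mu)$-regular.
\end{prop}

It is enough to verify the conditions in probability. By this we mean that the measures $\nu_N^\lambda$ converge jointly in law to $\lambda^a\mu$, and that the sums in (R1)--(R4) tend to zero in probability in the stated order of limits. Indeed, these objects are monotone in $\lambda$, $\delta$ and $r$. We may thus pass to a subsequence and apply Skorokhod's theorem to countably many of them, with the sums truncated at $1$.

\subsection{Scales and barriers}

Let $P$ be the transition matrix of simple random walk killed on leaving $V_N$. The next lemma is proved in Appendix~\ref{s:app}.

\begin{lem}\label{l:dec}
There are non-negative polynomials $\Gamma_j$, of degree less than $2^{j+1}$, with $\sum_{j\ge0}\Gamma_j(t)=1/(1-t)$ on $(-1,1)$ and the following properties. Write $h=\sum_{j\ge0}\phi_j$, where the $\phi_j$ are independent centered Gaussian fields with covariances $\Gamma_j(P)$. Put $h^{<j}:=\sum_{i<j}\phi_i$ and $h^{\ge j}:=h-h^{<j}$. Then
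\begin{gather}
\Var\phi_j(x)\le C\min\{1,2^{-j}d(x)\},\qquad\bbE\big(\phi_j(x)-\phi_j(y)\big)^2\le C2^{-j}|x-y|,\label{e:holder}\\
v_j(x):=\Var h_x^{\ge j}=g\log^+\!\big(2^{-j}d(x)\big)+O(1).\label{e:var}
\end{gather}
\end{lem}

By the bound on the degrees, the restrictions of $h^{<j}$ to two sets at distance at least $2^j$ are independent. Its law on a set depends only on the part of the boundary of $V_N$ within distance $2^j$ of that set.

For $2^j\le N$ put $k_j:=2+\log(N/2^j)$. Let $\cD_j$ be the partition of $V_N$ induced by the dyadic boxes of side $2^j$. It has at most $C\rme^{2k_j}$ elements. Fix a vertex $z_D$ in each $D\in\cD_j$ and set
\[
\Delta_j(x):=\max_{|y-x|\le2^{j+4}}\big|h_y^{\ge j}-h_x^{\ge j}\big|,\qquad H_D:=\max_{|y-z_D|\le2^{j+4}}h_y^{\ge j}.
\]

Tilting $\bbP$ by $\rme^{\lambda h_x}$ shifts each $\phi_i$ by $\lambda\Gamma_i(P)(x,\cdot)$. By~\eqref{e:holder} and Cauchy--Schwarz, this changes $\Delta_j(x)$ by at most $C|\lambda|$. By~\eqref{e:holder}, Dudley's bound and Gaussian concentration, $\Delta_j(x)$ therefore has a Gaussian tail under the tilted law, uniformly in $N$, $j$, $x$ and bounded $\lambda$. In particular
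\begin{equation}\label{e:HD}
\bbE\rme^{\lambda H_D}\le C_\lambda\rme^{\lambda^2v_j(z_D)/2}\le C_\lambda\rme^{g\lambda^2k_j/2}\qquad(\lambda>0).
\end{equation}
Define the barrier event
\[
\cE_{M,j}:=\Big\{\max_xh_x^{\ge i}\le\alpha gk_i+\tfrac2\alpha\log k_i+M\text{ for all }i\ge j\text{ with }2^i\le N\Big\}.
\]
Since $\alpha^2g=4$, Markov's inequality and~\eqref{e:HD} with $\lambda=\alpha$ give
\begin{equation}\label{e:barrier}
\bbP(\cE_{M,0}^{\rm c})\le C\sum_i\rme^{-\alpha M}k_i^{-2}\le C\rme^{-\alpha M}.
\end{equation}

Let $\wh\bbP_x$ be the law tilted by $\rme^{\alpha h_x}$. Under $\wh\bbP_x$ we may write $h_x^{\ge i}=\alpha v_i-W(v_i)$, where $v_i=v_i(x)$ and $W$ is a standard Brownian motion.

\begin{lem}\label{l:ballot}
Suppose that $d(x)\ge Nk_j^{-3}$. On $\cE_{M,j}$, and outside an event of $\wh\bbP_x$-probability at most $Ck_j^{-10}$, we have $W\ge-M-C\log k_j$ on $[0,v_j]$.
\end{lem}

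\begin{proof}
By~\eqref{e:var}, $v_i\ge gk_i-C\log k_j$, so the bound holds at the times $v_i$ with $i\ge j$ and $2^i\le N$. These times cut $[0,v_j]$ into at most $Ck_j$ intervals of bounded length. The probability that $W$ oscillates by more than $\log k_j$ on one of them is at most $Ck_j\rme^{-c(\log k_j)^2}$.
\end{proof}

We shall combine this with a consequence of the reflection principle. For $b\ge1$, and $W$ started anywhere in $[-b,b]$,
\begin{equation}\label{e:refl}
\bbP\big(W\ge-b\text{ on }[0,v],\ W(v)\le b\big)\le Cb^3v^{-3/2}.
\end{equation}

\begin{lem}\label{l:coarse}
For $\eps\in(0,1)$ and $M\ge0$, with $k=k_j$ and $\Xi_D:=\rme^{\alpha H_D-4k}$,
\[
\bbE\Big[\sum_{D\in\cD_j}\Xi_D^{1+\eps};\,\cE_{M,j}\Big]\le C_{M,\eps}\,k^{-3/2+4\eps}.
\]
\end{lem}

\begin{proof}
On $\cE_{M,j}$ we have $\Xi_D^\eps\le C_Mk^{2\eps}$. By~\eqref{e:var} and~\eqref{e:HD}, $\bbE\Xi_D\le C\rme^{-2k}\big((d(z_D)\vee2^j)/N\big)^2$. So the boxes with $d(z_D)<Nk^{-3}$ contribute at most $C_Mk^{2\eps-6}$, and those with $\Xi_D\le k^{-2/\eps}$ contribute at most $Ck^{-2}$.

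For the others, tilt at $x=z_D$ and use H\"older's inequality:
\[
\bbE\big[\Xi_D;\,\cE_{M,j},\,\Xi_D>k^{-2/\eps}\big]\le C\rme^{-2k}\,\wh\bbE_x\big[\rme^{\alpha\Delta_j(x)};\,\cE_{M,j},\,\Xi_D>k^{-2/\eps}\big]\le C_\eps\rme^{-2k}p^{1-\eps},
\]
where $p:=\wh\bbP_x(\cE_{M,j},\,\Xi_D>k^{-2/\eps})$. If $\Xi_D>k^{-2/\eps}$ and $\Delta_j(x)\le\log k$, then $W(v_j)\le C_\eps\log k$. Lemma~\ref{l:ballot} and~\eqref{e:refl} now give $p\le C_{M,\eps}k^{-3/2}(\log k)^3$. Sum over $D$.
\end{proof}

\subsection{One- and two-point estimates}

The fine field is handled by comparison with a tree. This use of Kahane's inequality is standard, see for instance~\cite{DRSV}.

\begin{lem}\label{l:fine}
For $0<s<a$ and $D\in\cD_j$, we have $\bbE\big(\sum_{x\in D}\rme^{\beta h_x^{<j}}\big)^s\le C_s\cZ_{2^{j+2}}^s$.
\end{lem}

\begin{proof}
For $\beta<\alpha$ use Jensen's inequality. Let $\beta\ge\alpha$. The map $f\mapsto(\sum_x\rme^{\beta f_x})^s$ is convex, so its mean increases when an independent centered field is added.

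By locality, the covariance of $h^{<j}$ on $D$ is unchanged when $V_N$ is intersected with the box $\wt V$ of side $3\cdot2^j$ concentric with the dyadic box of $D$. It is thus dominated, as a quadratic form, by the Green function of that intersection, and hence by that of $\wt V$. So we may replace $h^{<j}$ by the DGFF on $\wt V$, whose covariance on $D$ is $g\log(2^j/(|x-y|\vee1))+O(1)$.

Consider the branching random walk on the dyadic tree of depth $j$, with $\mathcal N(0,g\log2)$ steps. Its covariance is at most the previous one plus a constant, and the variances agree up to a constant. By Kahane's inequality~\cite{Kah} for the concave function $t^s$, it suffices to prove the bound for this walk.

Let $V(u)$ be $4|u|\log2$ minus $\alpha$ times the position of the vertex $u$ of the tree. Then $\bbE\sum_{|u|=1}\rme^{-V(u)}=1$ and $\bbE\sum_{|u|=1}V(u)\rme^{-V(u)}=0$. For $\beta>\alpha$, Madaule \cite[Proposition~2.1]{Mad} shows that for $j>1$ and $y\ge1$,
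\[
\bbP\Big(j^{3/(2a)}\sum_{|u|=j}\rme^{-V(u)/a}\ge\rme^{y/a}\Big)\le C(1+y)\rme^{-y}.
\]
For $\beta=\alpha$, the maximal inequality for the additive martingale gives $\bbP(\inf V<-y)\le\rme^{-y}$. The many-to-one formula and the ballot estimate give $\bbE[\sum_{|u|=j}\rme^{-V(u)};\,\inf V\ge-y]\le C(1+y)/\sqrt j$. Hence $\bbP(\sqrt j\sum_{|u|=j}\rme^{-V(u)}\ge\rme^y)\le C(1+y)\rme^{-y}$. In both cases the moments of order $s<a$ are bounded, which is the claim.
\end{proof}

For $\beta\ge\alpha$, definition~\eqref{e:mu} gives
\begin{equation}\label{e:ratio}
\Big(\frac{\cZ_{2^{j+2}}}{\cZ_N}\Big)^a\le C\rme^{-4k_j}\Big(\frac n{j+1}\Big)^{p_0},\qquad p_0:=\begin{cases}1/2&\text{if }\beta=\alpha,\\3/2&\text{if }\beta>\alpha.\end{cases}
\end{equation}
Note that $n/(j+1)\le k_j$. Lemma~\ref{l:fine} with $s=a/2$ and~\eqref{e:HD} yield $\bbE\mu_N(D)^{a/2}\le Ck_j\rme^{-3k_j/2}$. For $\beta<\alpha$ we simply have $\bbE\mu_N(D)\le C\rme^{-2k_j}$. Thus for all $\beta$,
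\begin{equation}\label{e:one}
\bbE\big[\mu_N(\rmB_{2^j}(x_N))\wedge1\big]\le C\rme^{-k_j}.
\end{equation}

For $D,D'\in\cD_j$, write $D\sim D'$ if their distance lies in $[2^j,2^{j+3}]$. When $j=0$ we also allow $D=D'$. Each box has a bounded number of such neighbors. Two vertices at distance in $[2^{j+2},2^{j+3})$ lie in neighboring boxes of $\cD_j$, and two vertices at distance less than $4$ are neighbors in $\cD_0$.

\begin{lem}\label{l:two}
Let $p:=0.51$ if $\beta\le\alpha$ and $p:=2$ if $\beta>\alpha$. Then, with $k=k_j$,
\[
\bbE\Big[\sum_{D\sim D'}\big(\mu_N(D)\wedge1\big)\big(k^{3/a}\mu_N(D')\wedge1\big);\,\cE_{M,j}\Big]\le C_M\,k^{-7/5}\Big(\frac n{j+1}\Big)^p .
\]
\end{lem}

\begin{proof}
Bound the summand by $k^{6\eps}\mu_N(D)^{a(1-\eps)}\mu_N(D')^{2a\eps}$. On $D\cup D'$ we have $h^{\ge j}\le H_D$, and the restrictions of $h^{<j}$ to $D$ and $D'$ are independent (they vanish if $j=0$). By Lemma~\ref{l:fine}, the conditional expectation of the sum given $(\phi_i)_{i\ge j}$ is at most
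\[
C_\eps k^{6\eps}\Big(\frac{\cZ_{2^{j+2}}}{\cZ_N}\Big)^{a(1+\eps)}\sum_D\rme^{(1+\eps)a\beta H_D}.
\]
If $\beta\ge\alpha$, take $\eps=1/100$ and apply~\eqref{e:ratio} and Lemma~\ref{l:coarse}. If $\beta<\alpha$, then by~\eqref{e:HD} the mean is at most $Ck^{6\eps}\exp(-\eps k(2-(1+\eps)g\beta^2/2))$. Since $g\beta^2/2<2$, this decays exponentially for small $\eps$.
\end{proof}

\subsection{High and critical temperatures}\label{ss:high}

\begin{proof}[Proof of Proposition~\ref{p:static} for $\beta\le\alpha$]
Take every vertex to be a cell and a trap. Then $\nu_N\le\mu_N$. Let $\cR_K$ be the union, over $j$ with $k_j\ge K$, of the boxes $D\in\cD_j$ which have a neighbor $D'$ with $\mu_N(D')>k_j^{-3}$. Summing Lemma~\ref{l:two} separately over $2^j\ge\sqrt N$ and $2^j<\sqrt N$ gives
\[
\bbE\big[\mu_N(\cR_K)\wedge1;\,\cE_{M,0}\big]\le C_M\big(K^{-2/5}+n^{-2/5}\big).
\]
By~\eqref{e:barrier}, $\mu_N(\cR_K)\to0$ in probability as $N\to\infty$ and then $K\to\infty$. For $x\notin\cR_K$ and $\delta=\rme^{-K}$, we have
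\begin{equation}\label{e:pot}
\sum_{|y-x|\le\delta N}\sfl(x,y)\mu_N(y)\le C\sum_{j\,:\,k_j\ge K}k_j\cdot k_j^{-3}\le\frac CK .
\end{equation}
Since $\mu_N(\bbT)$ is tight, this proves (R2).

For $x\notin\cR_K$ we also have $w(x)=gn\,\mu_N(x)\le n^{-2}$. So $\nu_N^\lambda-\lambda\mu_N\to0$ in total variation, in probability, and (R1) follows from (F1). Finally, the sum in (R3) is at most $C\sum k_j\,\mu_N(\rmB_{2^j}(x_N))$, summed over $2^j\le2\delta N$. It tends to zero in probability by~\eqref{e:one}.
\end{proof}

\section{The Trapping Landscape: Below the Maximum}\label{s:low}

In this section $\beta>\alpha$, so $\mu_N(x)=\rme^{\beta(h_x-m_N)}$. We use two more facts about the extremes. For every $\eps>0$ and $v>0$,
\begin{gather}
\lim_{v'\to\infty}\limsup_{N\to\infty}\bbP\Big(\mu_N\big(\{x:h_x<m_N-v'\}\big)\ge\eps\Big)=0,\label{e:low}\\
\lim_{r\to\infty}\limsup_{N\to\infty}\bbP\big(\exists\,x,y:\ h_x,h_y\ge m_N-v,\ r\le\|x-y\|\le N/r\big)=0,\label{e:DZ}
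\end{gather}
where $\|\cdot\|$ is the Euclidean norm on $\bbZ^2$. These are \cite[Lemma~3.2]{CGL} and \cite[Theorem~1.1]{DZ}.

Crude estimates will be made with the measure $\gamma(x):=\rme^{\alpha(h_x-m_N)}$. For any set $U$ and any non-negative random variable $F$,
\begin{equation}\label{e:gamma}
\mu_N(U)^a\le\gamma(U),\qquad\bbE[\gamma(x)F]\le Cn^{3/2}N^{-2}\,\wh\bbE_xF .
\end{equation}
In particular, with high probability $\gamma(V_N)\le n^2$, and then for all $v$,
\begin{equation}\label{e:crude}
\mu_N\big(\{x:h_x<m_N-v\}\big)\le n^2\rme^{-(\beta-\alpha)v}.
\end{equation}

\subsection{Separation of high points}

Put $\rho_0:=\rme^{\sqrt n}$ and $b:=L^7$. Call $x$ \emph{crowded} if $h_x\ge m_N-b$ and there is $z$ with $\rho_0\le|x-z|\le4\rho$ and $h_z\ge m_N-b$.

\begin{lem}\label{l:crowded}
With high probability, the crowded vertices have total $\gamma$-mass at most $n^{-1/5}$.
\end{lem}

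\begin{proof}
By~\eqref{e:gamma}, the vertices with $d(x)<N/n^3$ have expected mass at most $Cn^{-3/2}$. By~\eqref{e:barrier}, \eqref{e:gamma} and Markov's inequality, it suffices to show for the other vertices that
\begin{equation}\label{e:crowd}
\wh\bbP_x(x\text{ is crowded},\ \cE_{L,0})\le Cb^6n^{-7/4}.
\end{equation}
Let $J$ be the set of $j$ with $\rho_0/8<2^j\le\rho$. For $j\in J$, \eqref{e:var} gives $v_j\ge ck_j\ge c\sqrt n$ and $v_0-v_j\ge cj\ge c\sqrt n$. On the event in~\eqref{e:crowd} we have $W(v_0)\le3b$, and by Lemma~\ref{l:ballot} we may assume that $W\ge-3b$ on $[0,v_0]$. By~\eqref{e:refl} and the Markov property, the probability that in addition $W(v_j)\le3b$ for some $j\in J$ is at most
\[
Cb^6\sum_{j\in J}k_j^{-3/2}j^{-3/2}\le Cb^6n^{-7/4}.
\]

We may therefore assume that $W(v_j)>3b$ for all $j\in J$. By the Gaussian tail of $\Delta_j(x)$, we may also assume that $\Delta_j(x)\le b$ for all $j\in J$. A vertex $z$ as in the definition has $|x-z|\in[2^{j+2},2^{j+3})$ for some $j\in J$, and then $h_z^{\ge j}\le\alpha gk_j+C-2b$. The variable $h_z^{<j}$ is independent of $h_x^{<j}$ and of $(\phi_i)_{i\ge j}$, so the tilt does not affect it, and $\wh\bbE_x\rme^{\alpha h_z^{<j}}\le C4^j$. By Markov's inequality, the conditional probability that $h_z\ge m_N-b$ is at most
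\[
C4^j\rme^{4k_j-\alpha m_N-\alpha b}\le C4^{-j}n^{3/2}\rme^{-\alpha b}.
\]
The sum over $z$ and $j$ is at most $Cn^{5/2}\rme^{-\alpha b}$, which proves~\eqref{e:crowd}.
\end{proof}

\subsection{Defining the traps}

Put $T:=L^6$ and $I:=\{j:N^{1/4}\le2^j\le\sqrt N/2\}$. For $j\in I$ write $\phi_j=\sqrt{1-\eps_N}\,\phi_j'+\sqrt{\eps_N}\,\phi_j''$, where $\phi_j'$ and $\phi_j''$ are independent copies of $\phi_j$. Set
\[
\xi:=\sqrt{\eps_N}\sum_{j\in I}\phi_j'',\qquad h':=h-\xi ,
\]
and let $\cF'$ be generated by all the fields other than the $\phi_j''$. Then $\xi$ is independent of $\cF'$, and its restrictions to sets at distance at least $\sqrt N$ are independent. By locality and~\eqref{e:var}, we can choose $\eps_N\asymp T/n$ so that $\Var\xi_x=T$ whenever $d(x)\ge2\sqrt N$. Everywhere, $\Var\xi_x\le CT$.

The cells are the elements of $\cD_{j_1}$, where $n^3\rho_0\le2^{j_1}<2n^3\rho_0$. By~\eqref{e:holder} and a union bound,
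\begin{equation}\label{e:osc}
\bbP\big(\xi\text{ oscillates by more than }1/n\text{ on some cell}\big)\le C\rme^{-N^c}.
\end{equation}
Let $x_Q$ be the maximizer of $h'$ in $Q$, and define $y_Q$ by
\[
\rme^{-\beta y_Q}:=\sum_{x\in Q}\rme^{\beta(h_x'-m_N)} .
\]
Outside the event in~\eqref{e:osc}, $\beta^{-1}\log\mu_N(Q)$ is within $1/n$ of $\xi_{x_Q}-y_Q$. We call $Q$ a trap if
\begin{itemize}
\item[(T1)] $|y_Q-\alpha T|\le L^4$ and $d(x_Q)\ge\rho$;
\item[(T2)] no other cell $Q'$ has $y_{Q'}\le2\alpha T$ and $|x_Q-x_{Q'}|\le3\rho$.
\end{itemize}
The family $\cT$ is $\cF'$-measurable, and the marked vertices of traps are at least $3\rho$ apart. Hence the masses $(\mu_N(Q))_{Q\in\cT}$ are independent given $\cF'$.

\begin{lem}\label{l:dom}
With high probability, $\sum_{Q\notin\cT}\big(\ell^{1/a}\mu_N(Q)\wedge1\big)\le\ell\,n^{-1/6}$ for all $\ell\in[1,n]$.
\end{lem}

\begin{proof}
We first show that with high probability
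\begin{equation}\label{e:contains}
\text{every cell with }y_Q\le2\alpha T\text{ contains a vertex }z\text{ with }h_z\ge m_N-b .
\end{equation}
Since $\rme^{-\alpha y_Q}\le\sum_{x\in Q}\rme^{\alpha(h_x'-m_N)}$, the expected number of such cells is at most $Cn^{3/2}\rme^{2\alpha^2T}$. By a union bound given $\cF'$, with high probability they all have $\xi_{x_Q}\ge-C_1T$, if $C_1$ is large. They then have $\mu_N(Q)\ge\rme^{-C_2T}$. Since $b/T\to\infty$, \eqref{e:contains} follows from~\eqref{e:crude}.

Call $x$ \emph{exceptional} if it is crowded, if it is within distance $\rho_0$ of another cell, if $d(x)<N/n^3$, or if $|\xi_x-\alpha T|>L^4/2$. The second and third conditions hold for at most $CN^2/n^3$ vertices. For any other vertex, $\xi_x$ has law $\mathcal N(\alpha T,T)$ under $\wh\bbP_x$, so the fourth has probability at most $2\rme^{-L^2/8}$. By~\eqref{e:gamma} and Lemma~\ref{l:crowded}, the exceptional vertices have $\gamma$-mass at most $2n^{-1/5}$ with high probability.

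Work on these events, on $\{\gamma(V_N)\le n^2\}$, and outside the event in~\eqref{e:osc}. Let $x\in Q$ be non-exceptional with $h_x\ge m_N-L^2$. Then $-L^2\le\beta^{-1}\log\mu_N(Q)\le L$, which gives (T1). If (T2) failed, then $x$ would be crowded by~\eqref{e:contains}. So $Q$ is a trap.

Thus, outside the traps, every vertex with $h_x\ge m_N-L^2$ is exceptional. Since $t\wedge1\le t^a$, \eqref{e:gamma} shows that these vertices contribute at most $2\ell n^{-1/5}$ to the sum. By~\eqref{e:crude}, the lower vertices contribute at most $n^{2+1/a}\rme^{-(\beta-\alpha)L^2}$.
\end{proof}

\subsection{Law of large numbers for the traps}

Define the $\cF'$-measurable measure
\[
\Lambda_N:=\sum_{Q\in\cT}\frac{\rme^{-y_Q^2/(2T)}}{\beta\sqrt{2\pi T}}\,\delta_{x_Q}.
\]
The next lemma shows that this single measure governs the traps at all the relevant heights.

\begin{lem}\label{l:cell}
Let $F\not\equiv0$ be non-decreasing, with $0\le F(t)\le C(t\wedge1)$. Uniformly in $Q\in\cT$ and $|u|\le2L$, and with a deterministic bound on the error,
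\[
\bbE\big[F(\rme^{\beta u}\mu_N(Q))\,\big|\,\cF'\big]=(1+o(1))\,\rme^{\alpha u}\Lambda_N(Q)\int_0^\infty F(t)\,t^{-1-a}\,\rmd t .
\]
\end{lem}

\begin{proof}
We have $\Lambda_N(Q)\ge\rme^{-CT}$, and $F$ is monotone and bounded. So by~\eqref{e:osc} it suffices to prove the claim with $\rme^{\beta(\xi_{x_Q}-y_Q)}$ in place of $\mu_N(Q)$, for $|u|\le3L$. The left side then equals
\[
\beta\Lambda_N(Q)\int_\bbR F(\rme^{\beta s})\exp\Big(-\frac{y_Q}{T}(s-u)-\frac{(s-u)^2}{2T}\Big)\rmd s .
\]
By (T1), $|y_Q/T-\alpha|\le L^{-2}$. The exponential is therefore $(1+o(1))\rme^{\alpha u-\alpha s}$ for bounded $s$, and at most $2\rme^{\alpha u-\alpha s+|s|/L^2}$ for all $s$. Since $\beta>\alpha$, dominated convergence applies. Substitute $t=\rme^{\beta s}$.
\end{proof}

Take $F(t)=1-\rme^{-t}$ and use conditional independence and $t\wedge1\ge1-\rme^{-t}$. For any set $U$ and $|u|\le2L$, we get
\begin{equation}\label{e:lower}
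\bbE\big[\rme^{\beta u}\mu_N(U)\wedge1\,\big|\,\cF'\big]\ge c\,\Big(\rme^{\alpha u}\sum_{Q\in\cT,\,Q\subseteq U}\Lambda_N(Q)\Big)\wedge c .
\end{equation}

\begin{lem}\label{l:Lambda}
The measure $\Lambda_N$ converges in law to $\kappa_\beta Z$.
\end{lem}

\begin{proof}
Let $f$ be continuous and positive on $\bbT$, and put $c_a:=\int_0^\infty(1-\rme^{-t})t^{-1-a}\rmd t$. Since $\max_Q\Lambda_N(Q)\to0$, Lemma~\ref{l:cell} gives
\[
\bbE\Big[\exp\Big(-\sum_{Q\in\cT}f(x_Q/N)\mu_N(Q)\Big)\,\Big|\,\cF'\Big]=\exp\Big(-(1+o(1))\,c_a\int f^a\,\rmd\Lambda_N\Big).
\]
By Lemma~\ref{l:dom} with $\ell=1$, and by (F2), the mean of the left side tends to $\bbE\exp(-c_a\kappa_\beta\int f^a\,\rmd Z)$. So the Laplace functionals of $\Lambda_N$ converge to those of $\kappa_\beta Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:static} for $\beta>\alpha$]
We check the four conditions in probability.

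\smallskip\noindent\emph{(R1).} By Lemma~\ref{l:dom}, with high probability
\begin{equation}\label{e:nontraps}
\sum_{Q\notin\cT}\nu_N(Q)\le n^{-1/6},
\end{equation}
and $\nu_N^\lambda\le(\lambda\vee1)\nu_N$. Apply Lemma~\ref{l:cell} with $F(t)=t/(1+t)$ and $\rme^{\beta u}=\lambda\ell^{1/a}$. For $Q\in\cT$ this gives
\begin{equation}\label{e:mean}
\bbE\big[\nu_N^\lambda(Q)\,\big|\,\cF'\big]=(1+o(1))\,\frac{\pi}{\sin(\pi a)}\,\lambda^a\Lambda_N(Q).
\end{equation}
These variables are conditionally independent and at most $1/\ell$. For continuous $f$, the conditional variance of $\sum_{Q\in\cT}f(x_Q/N)\nu_N^\lambda(Q)$ is thus at most $C\Lambda_N(\bbT)/\ell$, which tends to zero. Now (R1) follows from Lemma~\ref{l:Lambda}.

\smallskip\noindent\emph{(R2).} Let $2^j\ge\sqrt N$ and $D\sim D'$ in $\cD_j$. Then $\cE_{M,j}\in\cF'$, both boxes are unions of cells, and $\mu_N(D)$ and $\mu_N(D')$ are independent given $\cF'$. Use~\eqref{e:lower} with $u=0$ and with $\rme^{\alpha u}=k_j^3$. Lemma~\ref{l:two} then gives
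\[
\bbE\Big[\sum_{D\sim D'}\big(\Lambda_N(D)\wedge1\big)\big(k_j^3\Lambda_N(D')\wedge1\big);\,\cE_{M,j}\Big]\le C_Mk_j^{-7/5}.
\]
Define $\cR_K$ as in Subsection~\ref{ss:high}, with $\Lambda_N$ in place of $\mu_N$ and using only $2^j\ge\sqrt N$. As there, $\Lambda_N(\cR_K)\to0$ in probability. Distinct traps are $3\rho$ apart, so only these scales are needed in~\eqref{e:pot}. With~\eqref{e:mean}, we get $\bbE[P_\delta(Q)\,|\,\cF']\le C/K$ for $\delta=\rme^{-K}$ and every trap $Q$ outside $\cR_K$. Since $\nu_N(Q)$ and $P_\delta(Q)$ are conditionally independent,
\[
\bbE\Big[\sum_{Q\in\cT}\nu_N(Q)(P_\delta(Q)\wedge1)\,\Big|\,\cF'\Big]\le C\Lambda_N(\cR_K)+\frac CK\Lambda_N(\bbT).
\]

\smallskip\noindent\emph{(R3).} We have $\nu_N(Q)\le\mu_N(Q)^a\le\gamma(Q)$. So the cells with $|x_Q-x_N|\le N/n^3$ contribute at most $(n+1)\gamma(\rmB_{2N/n^3}(x_N))$, whose mean tends to zero by~\eqref{e:gamma}. The other cells outside $\cT$ contribute at most $CLn^{-1/6}$, by~\eqref{e:nontraps}. By~\eqref{e:mean}, the contribution of the remaining traps has conditional mean at most
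\[
C\sum_{j\,:\,N/n^3\le2^j\le2\delta N}k_j\,\Lambda_N(\rmB_{2^j}(x_N)).
\]
By~\eqref{e:lower} and~\eqref{e:one}, $\bbE[\Lambda_N(\rmB_{2^j}(x_N))\wedge1]\le C\rme^{-k_j}$ for these $j$. So the last display tends to zero in probability.

\smallskip\noindent\emph{(R4).} Separation holds by (T2). Any cell other than $Q$ which meets $\rmB_\rho(x_Q)$ lies outside $\cT$, and it meets only one such ball. By~\eqref{e:nontraps} it remains to bound $\ell^{-1}\sum_{Q\in\cT}(w(Q\setminus\rmB_r(x_Q))\wedge1)$.

Fix $\eps>0$. Let $\cT'$ be the $\cF'$-measurable set of traps in which more than a fraction $\eps$ of $\sum_{x\in Q}\rme^{\beta h'_x}$ lies outside $\rmB_r(x_Q)$. Outside the event in~\eqref{e:osc}, the sum is at most
\[
\frac1\ell\sum_{Q\in\cT}\big(2\eps\,w(Q)\wedge1\big)+\frac1\ell\sum_{Q\in\cT'}\big(w(Q)\wedge1\big).
\]
By Lemma~\ref{l:cell}, this has conditional mean at most $C\eps^a\Lambda_N(\bbT)+C\Lambda_N(\cT')$. It therefore suffices to show that $\Lambda_N(\cT')\to0$ in probability as $N\to\infty$ and then $r\to\infty$.

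Let $G$ be the event that some $Q\in\cT'$ has $\mu_N(Q)\ge1$. Lemma~\ref{l:cell} with $F=\mathbf 1_{[1,\infty)}$ gives $\bbP(G\,|\,\cF')\ge1-\rme^{-c\Lambda_N(\cT')}$. On $G$, and outside the event in~\eqref{e:osc}, such a trap has $\mu_N(Q\setminus\rmB_r(x_Q))\ge\eps/2$. By~\eqref{e:low}, for large $v$ and up to an event of small probability, it contains a vertex $z\notin\rmB_r(x_Q)$ with $h_z\ge m_N-v$. Then also $h_{x_Q}\ge m_N-v-1$. By~\eqref{e:DZ}, $\bbP(G)\to0$ as $N\to\infty$ and then $r\to\infty$, as required.
\end{proof}

\section{Conclusion of the Proofs}\label{s:final}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}

Proposition~\ref{p:static} and the discussion before~\eqref{e:revuz} show that $A$ is almost surely well defined. One hypothesis of Proposition~\ref{p:dyn} remains to be checked. Statements of this type appear in \cite{GRV,RV15}, and we include a short argument for our setting.

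\begin{lem}\label{l:strict}
Almost surely, $A$ is strictly increasing.
\end{lem}

\begin{proof}
Fix $x$ in the open unit square. Choose disjoint open squares $U_k$ of side $4^{-k}$, for $k$ large, within distance $C4^{-k}$ of $x$. By the domain Markov property of the continuum field (see~\cite{BL20} for the critical case), $\mu$ is equivalent on $U_k$ to a measure $\mu^{U_k}$, where the $\mu^{U_k}$ are independent affine copies of $\mu$. Additive functionals with equivalent Revuz measures have the same times of increase.

Let $q_k$ be the conditional probability, given these measures, that Brownian motion started uniformly in $U_k$ makes the functional of $\mu^{U_k}$ positive before time $16^{-k}$ and before leaving $U_k$. By scaling the $q_k$ are i.i.d., and they are positive since $\mu^{U_k}\neq0$. The heat kernel lower bound at time $16^{-k}$ gives $\sfP_x(A_{2\cdot16^{-k}}>0)\ge cq_k$, whenever $\sfK_1\mu(x)<\infty$. Since $\limsup q_k>0$ almost surely, Blumenthal's law shows that $A$ becomes positive immediately under $\sfP_x$.

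By Fubini's theorem, almost surely this holds for almost every $x$. Now apply the Markov property at positive rational times.
\end{proof}

The choice $\ell=gn$ in~\eqref{e:w} gives $t_N=t_N^*$. For $\beta>\alpha$, the times in Theorem~\ref{thm:B} correspond to $\ell=(s_N/t_N)^a$, which is in the mixing regime. Pass to a subsequence along which $x_N/N$ converges and Proposition~\ref{p:static} applies. By Proposition~\ref{p:dyn}(i) or (ii), the quenched laws converge almost surely in that coupling. Every subsequence has such a further subsequence, so both theorems follow. \qed

\subsection{Proof of Theorem~\ref{thm:C}}

Let $\beta>\alpha$ and abbreviate $\Asl:=\Asl_a(1/(1+\theta))$. For $\varphi\in C(\bbT)$, consider the walk on $V_R^*$ started at $x$, with potential $h_R+\varphi(\cdot/R)$. Let $p_R(\varphi,x,r)$ be the conditional probability in~\eqref{e:aging} for this walk, with time $t_R^*$ and radius $r$.

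\begin{lem}\label{l:unif}
Let $\mathcal K\subset C(\bbT)$ be compact. Then $\bbE\sup_{\varphi\in\mathcal K}|p_R(\varphi,x,r)-\Asl|\to0$ as $r\to\infty$, uniformly in $R\ge r^2$ and $x\in V_R$.
\end{lem}

\begin{proof}
Take any sequence of parameters, and pass to a subsequence along which $x/R$ converges and Proposition~\ref{p:static} applies. Fix a realization which is regular and for which $A$ is strictly increasing. Any sequence in $\mathcal K$ has a uniformly convergent subsequence, along which~\eqref{e:stable} and Proposition~\ref{p:dyn}(iii) apply. So the supremum tends to zero almost surely, and it is bounded.
\end{proof}

\subsubsection{Sufficiency}
Assume~\eqref{e:range}. By passing to subsequences, we may suppose that $x_N/N$ converges and that $t_N/t_N^*$ has a limit in $[0,\infty]$. Note that $r_N=N^{o(1)}$. If the limit is infinite, then~\eqref{e:aging} follows from Propositions~\ref{p:static} and~\ref{p:dyn}(iii) in the mixing regime. If it is positive and finite, \eqref{e:aging} follows from Lemma~\ref{l:unif} with constant functions $\varphi$. From now on $t_N/t_N^*\to0$.

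We look for a scale on which $t_N$ is diffusive. For $M>0$ put
\[
\Theta_j:=\log t^*_{2^{j+5}}+\beta h_{x_N}^{\ge j}-\log t_N,\qquad j^*:=\max\{j\ge0:\Theta_j\le M\},\qquad R:=2^{j^*+5}.
\]
The increments $\Theta_{j+1}-\Theta_j$ are independent Gaussians, with means in $[c,C]$ and bounded variances.

By Doob's inequality, \eqref{e:var} and~\eqref{e:range}, we have $\sup_j|h_{x_N}^{\ge j}|=o(\log t_N)$ in probability. So with high probability $j^*$ exists, and $\log R/\log t_N\to1/(\alpha\beta g)$ in probability. In particular $r_N\le\sqrt R$ with high probability. The supremum of $|h_{x_N}^{\ge j}|$ over $2^{j+5}>N$ is tight and $t_N/t_N^*\to0$, so also $R\le N$ with high probability.

To control the coarse field at this random scale, define
\[
\|\phi_i\|:=|\phi_i(x_N)|+\max_{y\ne z\in\rmB_{2^i}(x_N)}\frac{|\phi_i(y)-\phi_i(z)|}{(2^{-i}|y-z|)^{1/4}} .
\]
By~\eqref{e:holder}, chaining and Gaussian concentration, these norms have uniformly Gaussian tails.

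\begin{lem}\label{l:scale}
The probability that $j^*$ exists and $\|\phi_{j^*+l}\|>K2^{l/8}$ for some $l\ge0$ tends to zero as $K\to\infty$, uniformly in $N$ and $M$.
\end{lem}

\begin{proof}
Read $\Theta_j$ with $j$ decreasing, and apply the Markov property at its first visit to a unit interval $J$. The drift and the bound on the variances give $\sum_j\bbP(\Theta_j\in J)\le C$, uniformly in $J$.

Fix $l$. If $j^*=i-l$, then
\[
0<\Theta_{i+1}-M\le\Upsilon_i:=C(l+1)+\beta\sum_{i'=i-l}^{i}\|\phi_{i'}\| .
\]
The pair $(\Upsilon_i,\phi_i)$ is independent of $\Theta_{i+1}$, and $\Upsilon_i/(l+1)$ has a uniformly Gaussian tail. By Cauchy--Schwarz,
\begin{align*}
\bbP\big(\|\phi_{j^*+l}\|>K2^{l/8}\big)&\le\sum_{m\ge0}\sum_{i\ge l}\bbP\big(\Theta_{i+1}-M\in(m,m+1]\big)\,\bbP\big(\Upsilon_i>m,\ \|\phi_i\|>K2^{l/8}\big)\\
&\le C(l+1)\exp\big(-cK^22^{l/4}\big).
\end{align*}
Sum over $l$.
\end{proof}

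Condition on $j^*=j$ and on $(\phi_i)_{i\ge j}$, which leaves the law of $h^{<j}$ unchanged. Choose $x'\in V_R$ such that, within distance $2^{j+1}$, the glued sides of $V_R$ lie relative to $x'$ as those of $V_N$ lie relative to $x_N$. This is possible since $R=2^{j+5}\le N$. Identify $\rmB_{2^j}(x_N)$ with $\rmB_{2^j}(x')$ by translation.

By locality, we can construct a DGFF $\wt h$ on $V_R$, independent of the conditioning, with $\wt h^{<j}=h^{<j}$ on this ball. There,
\[
\frac{\rme^{\beta h}}{t_N}=\frac{\rme^{\beta(\wt h+\varphi)}}{t_R^*},\qquad\varphi:=\frac{\Theta_j}{\beta}+\big(h^{\ge j}-h^{\ge j}_{x_N}\big)-\wt h^{\ge j}.
\]
So until it leaves the ball, $X_N(t_N\,\cdot)$ is the walk on $V_R^*$ with potential $\wt h+\varphi$, run on the timescale $t_R^*$.

Fix $\eps>0$. We have $0\le M-\Theta_{j^*}\le C+\beta\|\phi_{j^*}\|$. By Lemma~\ref{l:scale}, and by~\eqref{e:holder} for $\wt h^{\ge j}$, there is $K'$ \emph{independent of $M$} with the following property. For large $N$, with probability at least $1-\eps$, the function $\varphi-M/\beta$ extends, after rescaling by $R$, to a function on $\bbT$ whose supremum and $\frac14$-H\"older norms are at most $K'$. The corresponding functions $\varphi$ lie in a compact set $\mathcal K_M$.

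For $\varphi\in\mathcal K_M$, the exit time from the ball is at least $\rme^{M-\beta K'}$ times the exit time for $\varphi=0$, when the two walks are built from the same simple random walk. The ball has radius $R/32$. By Theorem~\ref{thm:A}, applied along subsequences, the latter exit time is bounded away from zero in probability on the scale $t_R^*$, uniformly in $x'$. We may therefore fix $M$ so that, for large $N$, the probability of an exit before time $1+\theta$ is at most $2\eps$.

Up to an error $C\eps$ in $L^1(\bbP)$, the left side of~\eqref{e:aging} thus equals $p_R(\varphi,x',r_N)$ with $\varphi\in\mathcal K_M$. Lemma~\ref{l:unif}, applied under the conditioning, completes the proof of~\eqref{e:aging}.

\subsubsection{Necessity}
Note that $\Asl<1$. Suppose first that $\log t_N\le C\sqrt{\log d(x_N)}$ along a subsequence. By~\eqref{e:var}, we then have $\beta h_{x_N}\ge2\log t_N$ with probability bounded away from zero. On this event the walk makes no jump before time $(1+\theta)t_N$, with conditional probability at least $1-(1+\theta)/t_N$. So~\eqref{e:aging} fails.

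Suppose next that $t_N\ge c_0s_N$ along a subsequence. Fix $\eps>0$, let $x^*$ be the maximizer of $h$, and put $r:=(r_N\wedge n)/2$. In the cluster process of (F2), with positive probability the highest point is above $0$ and all other clusters have total weight $\sum\rme^{\beta u}<\eps/2$. Together with~\eqref{e:low}, \eqref{e:DZ} and the tightness of $\mu_N(\bbT)$, this shows that the event
\[
\big\{h_{x^*}\ge m_N,\ \ \mu_N(V_N\setminus\rmB_r(x^*))\le\eps,\ \ \mu_N(V_N)\le\sqrt n\big\}
\]
has probability bounded away from zero.

Before hitting $x^*$, the walk visits $y$ at most $C\log(2+|y-x^*|)$ times on average. On the above event, the hitting time of $x^*$ therefore has mean at most $C\rme^{\beta m_N}(\eps n+\sqrt n\log n)\le C\eps s_N$. By the strong Markov property and~\eqref{e:rev}, the walk is in $\rmB_r(x^*)$ at both times $t_N$ and $(1+\theta)t_N$ with conditional probability at least $1-C\eps/c_0-2\eps$. For small $\eps$ this contradicts~\eqref{e:aging}. \qed

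\appendix
\section{Two Facts about Green Functions}\label{s:app}

Standard estimates for simple random walk are taken from~\cite{LL}.

\begin{lem}\label{l:K}
The estimate~\eqref{e:K} holds uniformly in $\omega\ge1$ and $x,y\in V_N^*$. For $\omega=1$, the rescaled kernel converges to the resolvent density of $\sfB$, uniformly away from the diagonal.
\end{lem}

\begin{proof}
Let $p_s$ be the transition kernel of the walk on $V_N^*$ with jump rate $1$. Then
\[
\sfK_q^N(x,y)=\frac1q+\frac1\omega\int_0^\infty\rme^{-qs/(\omega N^2)}\big(p_s(x,y)-N^{-2}\big)\,\rmd s .
\]
For $s\ge N^2$ we have $|p_s-N^{-2}|\le CN^{-2}\rme^{-cs/N^2}$, so this range contributes $O(1)$ to the integral. For $s\le N^2$ we have $p_s\le C/(s\vee1)$, so dropping the exponential costs $O(q)$. The local central limit theorem gives $\int_0^{N^2}p_s(x,y)\,\rmd s=g\log(N/(|x-y|\vee1))+O(1)$, as well as the second claim.
\end{proof}

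Finite range decompositions by Chebyshev polynomials are due to Bauerschmidt~\cite{Bau}. We use an explicit dyadic version, which lets us check the estimates up to the boundary.

\begin{proof}[Proof of Lemma~\ref{l:dec}]
The normalized Fej\'er kernel
\[
F_m(\cos\vartheta):=\Big(\frac{\sin(m\vartheta/2)}{m\sin(\vartheta/2)}\Big)^2
\]
is a polynomial of degree $m-1$ in $\cos\vartheta$. We have $F_1=1$ and $F_{2m}=F_m\cos^2(m\vartheta/2)$, whence $F_m(t)-F_{2m}(t)=\frac12m^2F_m(t)^2(1-t)$. So the polynomials $\Gamma_j:=\frac124^jF_{2^j}^2$ have the required degrees and sum.

The matrix $P$ has orthonormal eigenvectors
\[
e_p(x)=\frac2{N+1}\sin\big(p_1(x_1+1)\big)\sin\big(p_2(x_2+1)\big),\qquad p\in\frac{\pi}{N+1}\{1,\dots,N\}^2 .
\]
The eigenvalues $\cos\vartheta_p=\frac12(\cos p_1+\cos p_2)$ satisfy $\sin(\vartheta_p/2)\ge c\|p\|$. Hence $\Gamma_j(\cos\vartheta_p)\le C4^j\min\{1,(2^j\|p\|)^{-4}\}$. Moreover $e_p(x)^2\le CN^{-2}$ and $(e_p(x)-e_p(y))^2\le CN^{-2}\|p\|\,\|x-y\|$. Summing over $p$ gives
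\[
\Var\phi_j(x)\le C,\qquad\bbE\big(\phi_j(x)-\phi_j(y)\big)^2\le C2^{-j}\|x-y\| .
\]
The $e_p$ vanish on the outer boundary of $V_N$. Taking $y$ there gives the first bound in~\eqref{e:holder}. That bound gives the second one when the shortest path from $x$ to $y$ on the torus crosses the glued sides, since then $d(x),d(y)\le C|x-y|$.

By~\eqref{e:holder}, $v_j(x)\le C2^{-j}d(x)$, which proves~\eqref{e:var} when $d(x)\le2^{j+1}$. Otherwise, by locality, $\Var h_x^{<j}$ is the same as at the center of a box of side $2^{j+2}$. There the coarse part has bounded variance, so $\Var h_x^{<j}=g\log2^j+O(1)$. Since $\Var h_x=g\log d(x)+O(1)$, \eqref{e:var} follows.
\end{proof}

\end{document}
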